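\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CBbb}{\mathbb C}
\newcommand{\PBbb}{\mathbb P}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\ho}{\hat\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities of Hermitian-Yang-Mills metrics]{Singularities of admissible Hermitian-Yang-Mills metrics over normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an admissible Hermitian-Yang-Mills metric on a reflexive sheaf over a normal projective variety has almost algebraic singularities. For every $\epsilon>0$, it agrees with a smooth metric on a vector bundle over an alteration, up to the $\epsilon$-th power of the distance to the singular set. The rank, the dimension and the singularities are arbitrary. It follows that the metric has growth exponents along all arcs, and that they do not depend on the K\"ahler form. We then show that the approximation cannot be replaced by an exact resolution. On a cubic threefold, the Hermitian-Yang-Mills metric of a rank one sheaf has the transcendental growth exponent $\frac12+\frac16e^{-2}$.
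\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bando and Siu \cite{BS} extended the Donaldson-Uhlenbeck-Yau theorem to stable reflexive sheaves over K\"ahler manifolds. Chen \cite{Ch} proved it over all compact normal K\"ahler varieties (see also \cite{CW,CGN}). The resulting metric is obtained as a limit, away from the singular set. The goal of this paper is to describe it near that set.

We have two motivations. The first is the study of singularities of Hermitian-Yang-Mills connections. Over a smooth base, Chen and Sun \cite{CS} identified the tangent cone at a point in terms of the sheaf; a special case is in \cite{JSW}. The averages of sections over small balls then have rational growth rates. This says nothing pointwise in the directions in which the cone is singular or bubbling occurs. Over a general normal variety, the estimates of \cite{Ch} only place the metric between two fixed powers of the distance to the singular set.

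The second motivation is the comparison between gauge theory on $X$ and vector bundles on smooth models of $X$. Chen bounds the Yang-Mills energy by the discriminants of sheaves on resolutions. Langer \cite{La} has recently shown that the algebraic discriminant of a reflexive sheaf is an infimum over vector bundles on alterations. Both statements concern a single number. We show that the metric itself is a limit of vector bundles on alterations, and that in general the limit is not attained.

\subsection{Algebraic approximation}
Let $X\subset\PBbb^N$ be a normal projective variety of dimension $n\ge2$. Let $\omega$ be any K\"ahler form on $X$, so its local potentials are restrictions of smooth strictly plurisubharmonic functions. Let $\Ecal$ be a reflexive sheaf of rank $r$. Put
$$S=\mathrm{Sing}\,X\cup\mathrm{Sing}\,\Ecal,\qquad U=X\setminus S,\qquad d=\Big(\sum|f_i|^2\Big)^{1/2},$$
where the $f_i$ generate a twist of the ideal of $S$. Thus $d$ lies between two powers of the distance to $S$.

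We call a smooth Hermitian metric $H$ on $\Ecal|_U$ \emph{moderate} if $|\Lambda_\omega F_H|$ is bounded and local sections of $\Ecal$ and $\Ecal^*$ have norm $O(d^{-C})$ for some $C$. Admissible Hermitian-Yang-Mills metrics are moderate. Indeed, the argument of \cite[\S2.5]{Ch} shows that global sections are bounded whenever $F_H\in L^2$ and $\Lambda_\omega F_H\in L^\infty$, and it applies to the twists of $\Ecal$ and $\Ecal^*$.

Recall that an alteration is a proper, surjective, generically finite morphism.

\begin{thm}\label{main}
Let $H$ be a moderate metric on $\Ecal$, for example an admissible Hermitian-Yang-Mills metric. Let $\epsilon>0$.
\begin{enumerate}
\item There are an alteration $\varpi:X'\to X$ with $X'$ smooth and projective, a vector bundle $\Vcal$ on $X'$ equal to $\varpi^*\Ecal$ over $\varpi^{-1}(U)$, and a smooth metric $K_\Vcal$ on $\Vcal$, such that
\begin{equation}\label{approx}
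C^{-1}d^{\epsilon}K_\Vcal\le\varpi^*H\le Cd^{-\epsilon}K_\Vcal\quad\text{on }\varpi^{-1}(U).
\end{equation}
\item If $H'$ is moderate for any other K\"ahler form, then $C^{-1}d^\epsilon H\le H'\le Cd^{-\epsilon}H$.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{itemize}
\item The estimate is pointwise and uniform. It holds along non-isolated singularities and inside bubbling regions.
\item It concerns the metric, not its derivatives. Projectivity of $X$ is used in the proof, but the class of $\omega$ is arbitrary.
\end{itemize}
\end{rmk}

\subsection{Growth exponents}
An \emph{arc} is a holomorphic germ $\gamma:(\CBbb,0)\to X$ with $\gamma(t)\in U$ for $t\ne0$.

\begin{cor}\label{exponents}
Let $H$ be moderate. For every arc $\gamma$ and every germ $s\in\Ecal_{\gamma(0)}$ not vanishing identically along $\gamma$, the limit
$$\ord_\gamma(s)=\lim_{t\to0}\frac{\log|s(\gamma(t))|_H}{\log|t|}$$
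exists. For every real $c$, the germs satisfying $|s|_H=O(d^{c'})$ for some $c'>c$ form a coherent subsheaf of $\Ecal$. These numbers and sheaves do not depend on $\omega$ or $H$.
\end{cor}

Rank one sheaves are stable, so \cite{Ch} provides a metric on $\Ocal_X(B)$ for every Weil divisor $B$. This gives the following.

\begin{cor}\label{weil}
Let $\pi:Y\to X$ be a resolution which is an isomorphism over $X^{reg}$. The growth exponents of Hermitian-Yang-Mills metrics define a canonical additive pull-back from Weil divisors on $X$ to $\mathbb R$-divisors on $Y$. It preserves effectivity and extends the pull-back of $\mathbb Q$-Cartier divisors.
\end{cor}

\subsection{Transcendence}
In the theory of parabolic bundles (see \cite{Mo}), one model satisfies \eqref{approx} for all $\epsilon$ at once. Since the exponents above are invariants of the algebraic pair $(X,\Ecal)$, one might expect the same here. The exponents would then be rational. This is false already in rank one.

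\begin{thm}\label{trans}
Let $X=\{x_0x_1x_2=x_3^2x_4\}\subset\PBbb^4$, with any K\"ahler form. Let $\Ecal$ be the ideal sheaf of the plane $\{x_1=x_4=0\}$, with its admissible Hermitian-Yang-Mills metric. In the chart $x_0=1$, let $\gamma(t)=(t^q,t^{p+q},t^q,t^p)$ for integers $q\ge p\ge1$. Then the section $x_4$ of $\Ecal$ satisfies
$$\ord_\gamma(x_4)=\frac p2+\frac p6\,e^{2-2q/p}.$$
This is transcendental for $q>p$. In particular, no single pair $(X',\Vcal)$ satisfies \eqref{approx} for all $\epsilon$.
\end{thm}

\begin{rmk}
At small scales this threefold looks like two sheets joined along a long thin neck. The coupling of the sheets is inversely proportional to the length of the neck, as for the small eigenvalues of reducible degenerations \cite{DY,Ca}. The coupling acts over a range of scales comparable to that length, and this produces the exponential.
\end{rmk}

\subsection{Sketch of the proof}
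The main step is to show that $\log|s(z)|^2_H$ is a difference of quasi-plurisubharmonic functions of $(z,s)$, up to an error $\epsilon\log(1/d)$. We do not use tangent cones.
\begin{enumerate}
\item To each $z$ we attach a multipolarization $a\wedge b^{n-2}$ which sees all scales around $z$ down to a high power of $d(z)$. The form $a$ weights larger scales much more heavily than smaller ones. We solve a vortex equation for this multipolarization, with a term that detects $|s|$ near $z$.
\item The pointwise Bogomolov-Gieseker inequality on the total space of this family shows that the minimum of the Donaldson functional is plurisubharmonic in $(z,s)$, up to an explicit term.
\item The same inequality on a fibre, together with the Hodge index inequality, shows that the solution is almost Hermitian-Yang-Mills for $\omega$. So it is close to $H$ near $z$, and a difference of two minima recovers $\log|s(z)|_H^2$.
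\item Demailly's approximation and weak semistable reduction produce $\Vcal$.
\end{enumerate}

Several ingredients come from earlier work. The Bogomolov-Gieseker inequality for multipolarizations is the one used in \cite{Ch}. Step (2) is a variant of the positivity of the Weil-Petersson form, or of Moriwaki's relative Bogomolov inequality \cite{Mw}. The vortex term follows Bradlow \cite{Br}. The exponential weights are modelled on the elliptic regularization of gradient flows \cite{Il}.

Theorem \ref{trans} is proved by solving the tropical limit of the equation explicitly and using the solution as a barrier.

\section{Preliminary results}

\subsection{Set-up}
We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\Delta=\tr_\omega dd^c$. We denote by $F_h$ the curvature of $h$ multiplied by $\sqrt{-1}$. A holomorphic section then satisfies
\begin{equation}\label{boch}
dd^c|s|_h^2\ge-\langle F_hs,s\rangle,\qquad dd^c\log|s|_h^2\ge-\langle F_hs,s\rangle/|s|_h^2 .
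\end{equation}
For two metrics put $\sigma(H,h)=\log\tr(H^{-1}h+h^{-1}H)>0$. Then $e^{-\sigma}H\le h\le e^{\sigma}H$, and (see \cite[Lemma 3.1]{Si})
\begin{equation}\label{sigma}
\Delta\sigma(H,h)\ge-|\Lambda_\omega F_H|_H-|\Lambda_\omega F_h|_h .
\end{equation}

We may assume $S\neq\emptyset$. Fix a projective resolution $\pi:Y\to X$ which is an isomorphism over $U$, such that $D=\pi^{-1}(S)$ is a simple normal crossing divisor and $\hat\Ecal=\pi^*\Ecal/\text{torsion}$ is locally free. Fix a K\"ahler form $\theta$ on $Y$ and a smooth metric $K$ on $\hat\Ecal$. Put
$$R=-\log|s_D|^2\ge1 ,$$
where $s_D$ is the canonical section of $\Ocal(D)$. Near $D$, $R$ is comparable to $\log(1/d)$. A moderate metric satisfies $\sigma(H,K)\le CR$.

After twisting, we may assume that $\Ecal$ is generated by $\Gamma=H^0(X,\Ecal)$. Fix a Hermitian norm $\|\cdot\|$ on $\Gamma$ and an orthonormal basis $(s_i)$. Fix sections $(t_j)$ generating a twist $\Ecal^*(k_0)$, and a smooth metric on $\Ocal(k_0)$. For $k\ge1$ define
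$$\varphi(z,s)=\log\Big(\frac{|s(z)|_H^2}{\|s\|^2}+e^{-kR(z)}\Big),\qquad (z,s)\in U\times\PBbb(\Gamma),$$
where $\PBbb(\Gamma)$ is the space of lines in $\Gamma$. We fix $k$ so large that every $H$-unit vector at $z$ lifts to a section with $\|s\|^2\le e^{kR(z)}$. Then
\begin{equation}\label{dual}
\tfrac12|\xi|_{H}^2\le\sup_s\frac{|\xi(s(z))|^2}{\|s\|^2}e^{-\varphi(z,s)}\le|\xi|_{H}^2\qquad\text{for }\xi\in\Ecal^*|_z .
\end{equation}
So it suffices to study $\varphi$.

\subsection{The Hodge index inequality}
\begin{lem}\label{hodge}
Let $B$ be a product of $l-2$ positive $(1,1)$-forms on $\CBbb^l$, and let $a\ne0$ be a semipositive $(1,1)$-form. Let $G$ be a real $(1,1)$-form with values in Hermitian matrices such that $G\wedge a\wedge B=0$.
\begin{enumerate}
\item We have $-\tr G^2\wedge B\ge0$. If $a>0$, equality holds only for $G=0$.
\item Suppose that $a>0$ and $a\ge\lambda\eta$, where $\lambda>0$ and $\eta\geq 0$ has rank at most one. Then
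$$|G\wedge\eta\wedge B|^2\le\lambda^{-1}(-\tr G^2\wedge B)(\eta\wedge a\wedge B).$$
\end{enumerate}
\end{lem}

\begin{proof}
The form $Q(x,y)=x\wedge y\wedge B$ on real $(1,1)$-forms has signature $(1,l^2-1)$ \cite{Ti}. Expanding $G$ in an orthonormal basis of Hermitian matrices gives (1). For (2), let $\eta^\perp$ be the projection of $\eta$ to $a^\perp$. Since $Q(\eta,\eta)=0$ and $Q(a,a)\ge\lambda Q(\eta,a)$,
$$-Q(\eta^\perp,\eta^\perp)=\frac{Q(\eta,a)^2}{Q(a,a)}\le\lambda^{-1}Q(\eta,a).$$
Now apply the Cauchy-Schwarz inequality for $-Q$ on $a^\perp$.
\end{proof}

\subsection{A mean value inequality}
A Hermitian norm on $\CBbb^{N+1}$ and a point $z\in X$ determine affine coordinates $w\in\CBbb^N$ centred at $z$, up to a unitary map. In these coordinates the Fubini-Study form is $dd^c\log(1+|w|^2)$. Locally $\omega$ extends to a K\"ahler form on $\PBbb^N$. So for each $z$ there is an \emph{adapted} norm, for which
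\begin{equation}\label{adapted}
(1-C|w|)\,dd^c|w|^2\le\omega\le(1+C|w|)\,dd^c|w|^2\quad\text{on }X\cap\{|w|\le c_0\}.
\end{equation}
The constants $C$ and $c_0<1$ are independent of $z$. The adapted norms can be chosen in a fixed compact convex set $\Ncal$ of positive Hermitian forms.

\begin{lem}\label{mean}
After decreasing $c_0$, the following holds for every $z$ and its adapted norm. Let $\sigma\ge0$ be smooth on $U$ with $\sigma=O(R)$ and $\Delta\sigma\ge-g$, where $g\ge0$. Then for $\rho\le c_0/2$,
$$\rho^{-2n}\int_{|w|\le\rho}\sigma\,\omega^n\le C\int_X\sigma\,\omega^n+C\int_{|w|\le c_0}(|w|+\rho)^{2-2n}g\,\omega^n .$$
\end{lem}

\begin{proof}
Put $y=|w|^2+\rho^2$. By \eqref{adapted}, for $\kappa>0$,
$$\Delta y^{-\kappa}\le\kappa y^{-\kappa-1}\big((\kappa+1)|w|^2/y-n+C|w|\big).$$
Use this with $\kappa=n-1$ and $\kappa=n-\frac32$. For $C'$ large and $c_0$ small, the function $\psi=y^{1-n}+C'y^{3/2-n}$ satisfies $\Delta\psi\le-\rho^2y^{-n-1}$. Cut $\psi$ off in $\{c_0/2\le|w|\le c_0\}$, multiply $\Delta\sigma\ge-g$ by it, and integrate by parts.

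To justify the integration by parts, insert a further cut-off $\chi(R/j)$. Since $S$ has codimension at least two, $\pi^*\omega^{n-1}$ restricts to zero on each component of $D$. Hence $\sqrt{-1}\partial R\wedge\bar\partial R\wedge\pi^*\omega^{n-1}$ is bounded on $Y\setminus D$, and so is $dd^cR$. The volume of $\{R\ge j\}$ decays exponentially and $\sigma=O(R)$, so the extra terms tend to zero as $j\to\infty$.
\end{proof}

\subsection{Regularity at small scales}
\begin{lem}\label{small}
For every sufficiently large $t_0$ the following holds, uniformly for norms in $\Ncal$ and for $z\in U$ with $R(z)$ large.
\begin{enumerate}
\item The set $X_z=X\cap\{|w|^2\le e^{-t_0R(z)}\}$ is a graph over a domain in $T_zX$, whose slope tends to zero as $R(z)\to\infty$. The function $R-R(z)$ is bounded on it.
\item The difference $\varphi(x,s')-\varphi(z,s)$ is bounded for $x\in X_z$ and $\mathrm{dist}(s,s')^2\le e^{-t_0R(z)}$.
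\end{enumerate}
\end{lem}

\begin{proof}
Write $R=R(z)$. By the \L ojasiewicz inequality and the implicit function theorem, there is $C$ with the following property. The ball of radius $e^{-CR}$ about $z$ in $X$ is a graph which becomes smoothly close to a flat ball after rescaling to unit size. It lies in one chart of a fixed finite atlas trivializing $\hat\Ecal$, and the function $R$ has bounded oscillation on it. This proves (1).

Regard $H$ as a matrix on the rescaled ball, so that $e^{-CR}\le H\le e^{CR}$. Multiply it by a bounded factor $e^{C|w|^2}$, in the rescaled coordinate. Then $H$ is subharmonic as a matrix by \eqref{boch}, and $\Delta\log\det H$ is bounded.

Let $P_j\ge H$ be the harmonic matrix on the ball $B_j$ of radius $2^{-j}$ with boundary values $H$. The matrices $P_j(0)$ decrease and lie between $e^{-CR}$ and $e^{CR}$. So, given $\kappa>0$, there is $j\le CR/\kappa$ with $P_{j+1}(0)\ge(1-\kappa)P_j(0)$. Make a constant change of frame so that $P_j(0)=\mathrm{Id}$. Harnack's inequality gives $c\le P_j\le C$ on $\frac34B_j$.

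The function $\tr(P_j-H)\ge0$ has mean at most $r\kappa$ for the harmonic measure of $\partial B_{j+1}$. Taking $\kappa=c/2r$, we get $H\ge c/2$ at some point of $\partial B_{j+1}$. Harnack's inequality for the nonnegative function $C-\log\det H$ then bounds $\det H$ from below on $B_{j+1}$.

Thus $H$ is uniformly equivalent to the constant matrix $H(z)$ on a ball of radius $e^{-C'R}$. If $t_0$ is large, the difference $s'(x)-s(z)$ of suitable unit representatives has $H(z)$-norm at most $e^{-kR}$. This gives (2).
\end{proof}

We fix such a $t_0$ and put $T=t_0+3$.

\section{A family of auxiliary metrics}

The construction depends on parameters $A\ge1$, $\alpha\in[0,1]$ and $\delta\in(0,\frac12]$, an integer $q>k$, and a norm in $\Ncal$. It involves $H$ and $\omega$ only through $k$, $t_0$ and $\Ncal$.

From now on $C$ and $c$ are independent of these parameters and of $(z,s)$. A constant $C_*$ may also depend on $A,\alpha,q$, but not on $\delta$, the norm or $(z,s)$.

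\subsection{The equation}
Let $Z=Y\times\PBbb(\Gamma)$, with a K\"ahler form $\theta_Z$. We write points of $Y\times Z$ as $(x;z,s)$. The \emph{fibres} are those of the projection $\pr:Y\times Z\to Z$. Pull back from $\PBbb^N$ the Fubini-Study form $\omega_0$ in the variable $x$, and the function $\varrho^2=|x\wedge z|^2/(|x|^2|z|^2)$. Put
$$R_\delta=-\log(e^{-R(z)}+\delta),\qquad \ho=\omega_0+\delta\theta+C_1\theta_Z .$$
We have $dd^c\log\varrho^2\ge-\omega_0-C\theta_Z$ and $dd^c(-R_\delta)\ge-C\theta_Z$. Hence, for $C_1$ large,
$$\gamma_t=\ho+dd^c\log(\varrho^2+e^{-tR_\delta})\ge0\qquad(0\le t\le T).$$
Define K\"ahler forms on $Y\times Z$ by
$$a=\ho+\int_0^T\gamma_t\,Ae^{-At}dt,\qquad b=\ho+\int_0^T\gamma_t\,e^{-t}dt,\qquad \nu=\ho+\alpha b,$$
and let $\Omega=a\wedge b^{n-2}$. Their cohomology classes are bounded. The forms $a$ and $b$ are uniformly equivalent, with a constant depending on $A$.

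For a metric $h$ on $\hat\Ecal$ put $V=V_0+V_1$, where
$$V_0=\sum|s_i|_h^2+\sum|t_j|_h^2,\qquad V_1=\frac1q\log\big(\varrho^{2q}+e^{-qt_0R_\delta}W\big),\qquad W=\frac{|s(x)|_h^2}{\|s\|^2}+e^{-kR_\delta}.$$
Let $L$ be the function obtained from $V_1$ by replacing $W$ with $1$.

Define the $h$-self-adjoint endomorphism $m=m_0+m_1$ by $\frac{d}{d\tau}V_i(he^{\tau u})|_{\tau=0}=\tr(m_iu)$. Then $m_1\ge0$ and $\tr m_1\le1$. Also $m_0=m_+-m_-$, where $m_+=\sum s_i\otimes s_i^*$ and $m_-=\sum t_j^*\otimes t_j$. Note that
\begin{equation}\label{pair}
\tr(m_+m_-)=\sum|t_j(s_i)|^2
\end{equation}
is bounded and independent of $h$.

Increase $C_1$ if necessary. By \eqref{boch} and the convexity of $\log\sum e^{y_i}$, any smooth metric $h$ on $\hat\Ecal$ over $Y\times Z$ satisfies
\begin{equation}\label{ddV}
dd^cV_0\ge-\tr(m_0F_h)-CV_0\,\ho,\qquad dd^cV_1\ge-\tr(m_1F_h)-\ho,\qquad dd^cL\ge-\ho .
\end{equation}

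For $h=Ke^u$, let $\BC(h)=\int_0^1\tr(uF_{Ke^{\tau u}})\,d\tau$ be the Bott-Chern form \cite{Do}. It satisfies $dd^c\BC(h)=\frac12\tr F_K^2-\frac12\tr F_h^2$. On each fibre consider
$$J(h)=\int_Y\big(\BC(h)+V(h)\,\nu\big)\wedge\Omega .$$
Since $\Omega$ is closed, the Euler-Lagrange equation of $J$ is
\begin{equation}\label{vortex}
G\wedge\Omega=0\ \text{ on the fibre},\qquad\text{where } G=F_h+m\,\nu .
\end{equation}

\begin{lem}\label{exist}
Equation \eqref{vortex} has a unique solution $h$. It depends smoothly on $(z,s)$, on $\alpha$ and on the norm, and it satisfies $V_0\le C$.
\end{lem}

\begin{proof}
Donaldson's functional and $V_1$ are convex along the paths $he^{\tau u}$. The Hessian of $V_0$ is positive definite, because the $s_i$ generate $\hat\Ecal$. So a solution is unique, and the linearized equation at a solution is invertible. This also gives smooth dependence.

Write $\Delta_\Omega f=dd^cf\wedge\Omega/(\nu\wedge\Omega)$ on a fibre. By \eqref{pair}, \eqref{ddV} and $\ho\le\nu$, a solution satisfies
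$$\Delta_\Omega V_0\ge\tr(m_0m)-CV_0\ge\frac{V_0^2}{2r}-CV_0-C .$$
The maximum principle gives $V_0\le C$.

It remains to prove existence, and here constants may depend on all the parameters. Choose smooth positive $K$-self-adjoint endomorphisms $P,P'$ with $(F_K+(m(K)+P-P')\nu)\wedge\Omega=0$. For $\tau\in[0,1]$, replace $V$ by
$$V+(1-\tau)\tr(PK^{-1}h+P'h^{-1}K).$$
Locally the new term is a sum of squared norms of vectors and covectors. So it is convex, and the set of solvable $\tau$ is open. It contains $0$, where $K$ is a solution.

To see that this set is closed, we first bound $h$. As in \eqref{pair}, the pairing of $m_+$ with the new negative term of $m$ does not depend on $h$. Hence $\Delta_\Omega\tr m_+\ge(\tr m_+)^2/r-C$, and so $h\le CK$. The function $y=-\log\det(K^{-1}h)$ now satisfies $\Delta_\Omega y\ge\tr m_--C$. Integration bounds $\int\tr m_-$. Since $y\le r\log\tr m_-+CR$, this bounds $\int y$ from above, and Green's formula bounds $\sup y$. Thus $h$ is uniformly equivalent to $K$ and has bounded mean curvature.

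Suppose the gradient of $h$ were unbounded. Rescaling at its maxima would give a nonconstant metric $h$ on the trivial bundle over flat $\CBbb^n$, with $\Lambda F_h=0$ and with $h$ and $h^{-1}$ bounded. Both matrices are subharmonic. A bounded subharmonic function converges to its supremum in mean over large balls. So $h$ converges in mean to a constant matrix $M$, with $h\le M$ and $h^{-1}\le M^{-1}$. Then $h=M$, a contradiction. Hence the gradient is bounded, and elliptic regularity bounds all derivatives.
\end{proof}

From now on $h$ denotes this solution, viewed as a metric over $Y\times Z$. The bound on $V_0$ gives
\begin{equation}\label{apriori}
|m|\le C,\qquad e^{-kR_\delta}\le W\le C,\qquad \sigma(h,K)(x)\le CR(x).
\end{equation}

\subsection{Bogomolov-Gieseker inequalities}
By \eqref{ddV}, there is a uniform $C_0\ge1$ with $dd^cV+C_0\ho\ge-\tr(mF_h)$. Consider the closed $(2,2)$-form
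$$\Xi=-\tfrac12\tr F_h^2+(dd^cV+C_0\ho)\wedge\nu$$
on $Y\times Z$. Its cohomology class is bounded. Completing the square gives
\begin{equation}\label{square}
\Xi\ge-\tfrac12\tr G^2+\tfrac12\tr(m^2)\,\nu^2\ge-\tfrac12\tr G^2,
\end{equation}
in the sense that the differences are sums of products of semipositive $(1,1)$-forms.

\begin{prop}\label{BG}
\begin{enumerate}
\item The form $\Theta_\alpha=\pr_*(\Xi\wedge\Omega)$ is a closed semipositive $(1,1)$-form on $Z$, with bounded cohomology class.
\item On every fibre, $-\tr G^2\wedge b^{n-2}\geq 0$, and
$$\int_Y-\tr G^2\wedge b^{n-2}\le C,\qquad\int_Y|F_h|_b^2\,b^n\le C_A,$$
where $C_A$ depends on $A$ but on no other parameter.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Restrict to the preimage of a disc in $Z$ with coordinate $\zeta$. Equation \eqref{vortex} says that $G\wedge\sqrt{-1}d\zeta\wedge d\bar\zeta\wedge\Omega=0$. Lemma \ref{hodge}, in dimension $n+1$ and with $B=\Omega$, gives $-\tr G^2\wedge\Omega\ge0$. Now use \eqref{square}.

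(2) Apply Lemma \ref{hodge} on the fibre with $B=b^{n-2}$. By \eqref{square}, the first integral is at most $2\int_Y\Xi\wedge b^{n-2}$, which is cohomological. Since $a$ and $b$ are uniformly equivalent, the strict inequality in Lemma \ref{hodge} and compactness give $|G|_b^2\,b^n\le C_A(-\tr G^2\wedge b^{n-2})$. Finally, $|m\nu|_b\le C$.
\end{proof}

It is essential below that the first bound in (2) does not depend on $A$.

\subsection{The minimum of the functional}
Write $h_\alpha$ for $h$, and let $J_\alpha=J(h_\alpha)$, a smooth function on $Z$. For $\alpha>0$ put
$$\Phi_\delta=\frac{J_\alpha-J_0}{\alpha}-\int_YL\,b\wedge\Omega .$$
Since $h_\alpha$ is a critical point, $\partial_\alpha J_\alpha=\int_YV(h_\alpha)\,b\wedge\Omega$. Therefore
\begin{equation}\label{Phi}
\Phi_\delta=\frac1\alpha\int_0^\alpha\!\!\int_Y\big(V(h_{\alpha'})-L\big)\,a\wedge b^{n-1}\,d\alpha' .
\end{equation}
By \eqref{apriori}, $|\Phi_\delta|\le CR(z)$.

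\begin{prop}\label{dsh}
\begin{enumerate}
\item We can write $\Phi_\delta=\psi_1^\delta-\psi_2^\delta$, where $dd^c\psi_i^\delta\ge-C_*\theta_Z$ and $\|\psi_i^\delta\|_{L^1(Z)}\le C_*$.
\item Changing the norm in $\Ncal$ changes $\Phi_\delta$ by at most $C_*$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $dd^cJ_\alpha=\Theta_\alpha+\pr_*\big((\frac12\tr F_K^2-C_0\ho\wedge\nu)\wedge\Omega\big)$. Hence
$$dd^c\Phi_\delta=\alpha^{-1}\Theta_\alpha-\Big(\alpha^{-1}\Theta_0+\pr_*\big((C_0\ho+dd^cL)\wedge b\wedge\Omega\big)\Big).$$
This is a difference of two closed semipositive forms whose classes are bounded by $C_*$. Let $\psi_2^\delta$ be the potential of the second form relative to its harmonic representative, normalized by $\sup\psi_2^\delta=0$. Put $\psi_1^\delta=\Phi_\delta+\psi_2^\delta$. The $L^1$ bounds follow from the compactness of normalized quasi-plurisubharmonic functions and from $|\Phi_\delta|\le CR$.

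(2) Differentiate along a segment in $\Ncal$, on a fixed fibre. The derivatives of $a,b,\nu$ are $dd^c$ of uniformly bounded functions. The derivatives of $V$ (for fixed $h$) and of $L$ are uniformly bounded. The variation of $h$ does not contribute, since $h$ is critical.

After integration by parts, it suffices to bound the masses of $dd^c\BC(h)$, $dd^cV$ and $dd^cL$ against products of $a,b,\nu$ of complementary degree. For the first, use Proposition \ref{BG}(2) for $F_h$ and a cohomological bound for $F_K$. The other two give top-degree forms with integral zero. They are bounded below by $-C_A(1+|F_h|_b)\,b^n$, so their masses are bounded as well.
\end{proof}

\section{Proof of the approximation theorem}

In \S\ref{comp} and \S\ref{recover} we fix $(z,s)$ with $z\in U$ and with $R(z)$ large in terms of $A$ and $q$. We use the norm adapted to $z$ and work on the fibre over $(z,s)$. We write $R$ for the number $R_\delta$, which tends to $R(z)$ as $\delta\to0$. The symbol $o_\delta$ denotes a quantity that tends to zero as $\delta\to0$, uniformly in $\alpha$.

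\subsection{Comparison with the given metric}\label{comp}
Put
$$\ell=\log|w|^2,\qquad\beta=dd^c\ell\ge0,\qquad\eta=\sqrt{-1}\partial\ell\wedge\bar\partial\ell .$$
Then $dd^c|w|^2=|w|^2(\beta+\eta)$. Stokes' theorem bounds the following masses in terms of the degree of $X$:
\begin{equation}\label{lelong}
\int_{\ell_1\le\ell\le\ell_2}\eta\wedge\beta^{n-1}\le C(\ell_2-\ell_1).
\end{equation}

On the fibre, $\gamma_t=\delta\theta+dd^c\log(|w|^2+c_t)$ with $c_t=(1+e^{tR})^{-1}$. Define
$$p_A(\ell)=\frac{e^\ell}{e^\ell+1}+\int_0^T\frac{e^\ell}{e^\ell+c_t}Ae^{-At}dt .$$
Then $a$ and $b$ are obtained from
$$a_0=p_A\beta+p_A'\eta,\qquad b_0=p_1\beta+p_1'\eta$$
by adding forms between $\delta\theta$ and $2\delta\theta$. Clearly $0\le p_A'\le p_A\le2$ and $|p_A''|\le p_A'$.

Let $\Acal=\{-(T-1)R\le\ell\le2\log c_0\}$. We claim that on $\Acal$,
\begin{equation}\label{weights}
p_A\le\frac{CR}{A}\,p_A',\qquad p_1\ge c,\qquad p_1'\ge c\max(R^{-1},|w|^2).
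\end{equation}
Write $\ell=-t_*R$. The first term of $p_A$, and each term with $t\le t_*$, is at most three times its derivative. The terms with $t\ge t_*$ add up to at most $e^{-At_*}$. The terms with $t_*\le t\le t_*+1/R$ contribute at least $c(A/R)e^{-At_*}$ to $p_A'$. This proves the first inequality. The second comes from the terms with $t\ge T-1$. The third follows from the first two and from the first term of $p_1$.

\begin{prop}\label{close}
For $e^{-(T-2)R}\le\rho^2\le c_0^2/4$,
$$\rho^{-2n}\int_{|w|\le\rho}\sigma(H,h)\,\omega^n\le C(\alpha+A^{-1/2})R+C_A\sqrt R+o_\delta .$$
\end{prop}

\begin{proof}
By \eqref{apriori}, $\int_X\sigma(H,h)\,\omega^n\le C$. By \eqref{sigma} and Lemma \ref{mean}, it therefore suffices to prove the stated bound for
$$\int_{|w|\le c_0}(|w|+\rho)^{2-2n}|F_h\wedge\omega^{n-1}| .$$

\emph{The main term.} Apply Lemma \ref{hodge}(2) with $\lambda=p_A'$. By Proposition \ref{BG}(2), \eqref{lelong} and \eqref{weights},
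$$\int_\Acal|G\wedge\eta\wedge b^{n-2}|\le C\Big(\int_\Acal\frac{\eta\wedge a\wedge b^{n-2}}{p_A'}\Big)^{1/2}\le\frac{CR}{\sqrt A}+o_\delta .$$
Also $\int_\Acal\nu\wedge\eta\wedge b^{n-2}\le C+C\alpha R+o_\delta$. Since $F_h=G-m\nu$, we obtain
$$\int_\Acal|F_h\wedge\eta\wedge b^{n-2}|+\int_\Acal|F_h\wedge b^{n-1}|\le C(\alpha+A^{-1/2})R+C_A+o_\delta .$$
Here $b$ may be replaced by $b_0$ at the cost of $o_\delta$. Indeed $|\eta|_b\le CR$ on $\Acal$, the curvature is bounded in $L^2(b)$, and $\int|\delta\theta|_b^2\,b^n\le C\delta$. Since $\eta^2=0$,
$$(\beta+\eta)^{n-1}=p_1^{1-n}\big(b_0^{n-1}+(n-1)(p_1-p_1')\,\eta\wedge b_0^{n-2}\big).$$
So the same bound holds for $\int_\Acal|w|^{2-2n}|F_h\wedge(dd^c|w|^2)^{n-1}|$.

\emph{The change from $dd^c|w|^2$ to $\omega$.} The last identity gives $(\beta+\eta)^{n-1}\le Cb^{n-1}/p_1'$. By \eqref{weights}, $|w|/p_1'\le C\sqrt R$. Hence, by \eqref{adapted},
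$$\pm|w|^{2-2n}\big(\omega^{n-1}-(dd^c|w|^2)^{n-1}\big)\le C\sqrt R\;b^{n-1}\quad\text{on }\Acal .$$
The resulting error is at most $C\sqrt R\int|F_h|_b\,b^n\le C_A\sqrt R$.

\emph{The inner ball.} Where $\ell\le-(T-1)R$, the terms of $b$ with $|t-(T-1)|\le1/R$ give $\omega\le CRe^{-(T-1)R}\,b$. Since $\rho^2\ge e^{-(T-2)R}$, this region contributes at most $C_A(Re^{-R})^{n-1}$.
\end{proof}

\subsection{Recovering the norm of a section}\label{recover}
\begin{prop}\label{signal}
For every $\epsilon>0$ there are $A,\alpha,q$ and $\lambda>0$ such that, for any fixed norm in $\Ncal$,
$$\limsup_{\delta\to0}|\lambda\Phi_\delta(z,s)-\varphi(z,s)|\le\epsilon R(z)+C_*\qquad\text{on }U\times\PBbb(\Gamma).$$
\end{prop}

\begin{proof}
Both functions are $O(R(z))$, so we may assume that $R(z)$ is large. By Proposition \ref{dsh}(2), we may use the norm adapted to $z$.

In \eqref{Phi} the integrand is bounded by $CR$. So, up to $o_\delta$, we may replace $a\wedge b^{n-1}$ by
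$$\mu=a_0\wedge b_0^{n-1}=P\beta^n+P'\eta\wedge\beta^{n-1},\qquad P=p_Ap_1^{n-1}.$$
By Lemma \ref{small}(1) and Stokes' theorem, two things happen uniformly as $R\to\infty$. The mass of $\beta^n$ on $\{-\infty<\ell\le-t_0R\}$ tends to zero, and
$$\mu\{\ell\le-tR\}\longrightarrow M(t):=(2\pi)^n(e^{-At}-e^{-AT})(e^{-t}-e^{-T})^{n-1}\qquad(t_0\le t\le T).$$

The term $V_0$ contributes $O(1)$ to \eqref{Phi}. By \eqref{apriori}, the function
$$q(V_1-L)=\log\frac{\varrho^{2q}+e^{-qt_0R}W}{\varrho^{2q}+e^{-qt_0R}}$$
is bounded by $CR$ everywhere, and by $C_*$ where $\ell\ge-t_0R$. On the annulus
$$\Acal'=\{-(t_0+1)R\le\ell\le-(t_0+k/q)R\}$$
it equals $\log W+O(1)$. By Lemma \ref{small},
$$|\log W-\varphi(z,s)|\le\min\big(\sigma(H,h)+C,\ CR\big)\quad\text{on }\Acal'.$$

We integrate this error against $\mu$. The part $P\beta^n$ contributes $o(R)$. For the other part, note that $|P''|\le CP'$ and $\eta\wedge\beta^{n-1}\le C|w|^{-2n}\omega^n$. Divide $\Acal'$ into shells of unit length in $\ell$. Since $t_0+1=T-2$, Proposition \ref{close} applies to each shell and to each $h_{\alpha'}$ with $\alpha'\le\alpha$. The suprema of $P'$ over the shells add up to at most $CP(-t_0R)$. So this part contributes at most
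$$CM(t_0)(\alpha+A^{-1/2})R+o(R)+o_\delta.$$

Put $\lambda=q/M(t_0)$. Collecting the terms,
$$\limsup_{\delta\to0}|\lambda\Phi_\delta-\varphi|\le C\Big(\alpha+A^{-1/2}+\frac{M(t_0+1)}{M(t_0)}+1-\frac{M(t_0+k/q)}{M(t_0)}\Big)R+o(R).$$
Here $o(R)$ is uniform in $(z,s)$ for fixed $A,\alpha,q$. We have $M(t_0+1)\le e^{-A}M(t_0)$. Choose $A$ large and $\alpha$ small, and then $q$ large.
\end{proof}

Given two moderate metrics, possibly for different K\"ahler forms, we can use the same $\Ncal,k,t_0,A,\alpha,q$ for both. The function $\lambda\Phi_\delta$ is then the same. So Proposition \ref{signal} and \eqref{dual} prove Theorem \ref{main}(2).

By Proposition \ref{dsh}(1), along a sequence $\delta\to0$ the functions $\lambda\psi_i^\delta$ converge almost everywhere to quasi-plurisubharmonic functions $\psi_i$ on $Z$. Therefore
\begin{equation}\label{diff}
|\varphi-(\psi_1-\psi_2)|\le\epsilon R+C_*\quad\text{almost everywhere on }Z.
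\end{equation}

\subsection{Construction of the vector bundle}
We now prove Theorem \ref{main}(1). In this subsection $R$ is again the function $R(z)$, and $O(1)$ may depend on all the choices made.

\emph{Step 1: algebraic singularities.} Fix an integer $j\ge t_0$ and put $\rho=c|s_D(z)|^j$ with $c$ small. For a function $\psi$ on $Z$, let $\psi^*$ be its supremum over the ball of radius $\rho$ about the given point. By Lemma \ref{small}, $\varphi$ and $R$ have bounded oscillation on these balls. For quasi-plurisubharmonic functions the supremum equals the essential supremum. So \eqref{diff} gives
$$|\varphi-(\psi_1^*-\psi_2^*)|\le\epsilon R+O(1)\quad\text{everywhere on }U\times\PBbb(\Gamma).$$

Let $\psi$ be $\psi_1$ or $\psi_2$. We use Demailly's approximation by Bergman kernels \cite{De}, in its standard form on a projective manifold. For every large $l$ there are sections $f_i$ of an ample line bundle on $Z$ such that $\psi^{(l)}=\frac1l\log\sum|f_i|^2$ satisfies
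$$\psi-O(1)\le\psi^{(l)}\le\sup_{B(\cdot,\rho')}\psi+\frac{2\dim Z}{l}\log\frac1{\rho'}+O(1)$$
for all small $\rho'$. In coordinates, the supremum of a plurisubharmonic function over a ball is convex in the logarithm of the radius. So doubling a small radius changes the supremum of $\psi$ by $O(1)$. Hence, for $l$ large,
$$|\psi^*-(\psi^{(l)})^*|\le\epsilon R+O(1).$$

The vanishing orders of the $f_i$ on $Z$ are bounded by some integer $e$. Cauchy's estimates and Taylor's formula give
$$l\,(\psi^{(l)})^*=\log\sum_{i,\ |I|\le e}\big|s_D^{\,j|I|}\,\partial^If_i\big|^2+O(1).$$
The functions $s_D^{\,j|I|}\partial^If_i$ generate a coherent ideal, which does not depend on the coordinates or trivializations and is trivial over $U$. We thus get ideals $\mathfrak a_1,\mathfrak a_2$ on $Z$ such that
$$|\varphi-g|\le3\epsilon R+O(1),\qquad g=\frac1l\big(\log|\mathfrak a_1|^2-\log|\mathfrak a_2|^2\big).$$
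By \eqref{dual}, $|\xi|_H^2$ agrees, up to a factor $e^{3\epsilon R+O(1)}$, with
$$|\xi|_g^2:=\sup_s\frac{|\xi(s(z))|^2}{\|s\|^2}e^{-g(z,s)} .$$

\emph{Step 2: the bundle.} Principalize the $\mathfrak a_i$ and extract $l$-th roots on a finite cover. This gives a smooth projective alteration $Z_1\to Z$ on which $g=\log|s_B|^2+O(1)$ for a Cartier divisor $B$ lying over $D$.

Apply weak semistable reduction \cite{AK} to the Stein factorization of $Z_1\to Y$. We get a smooth projective alteration $X'\to Y$ and a flat projective morphism $\tau:Z'\to X'$ with reduced fibres, where $Z'$ is a modification of the main component of the base change of $Z_1$. Let $\mathcal L$ be the pull-back of $\Ocal_{\PBbb(\Gamma)}(1)\otimes\Ocal(-B)$ to $Z'$.

Over a dense Zariski open subset of $X'$, the fibres of $\tau$ map onto $\PBbb(\Gamma)$. There a covector $\xi$ defines the section $\xi(s)/s_B$ of $\mathcal L$ on the fibre, and the supremum norm of this section is uniformly equivalent to $|\xi|_g$.

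Choose a very ample line bundle $\mathcal L'$ on $Z'$ such that $\mathcal P=\tau_*(\mathcal L\otimes\mathcal L')$ is locally free and commutes with base change. The supremum over the fibres is a continuous norm on $\mathcal P$, because $\tau$ is proper and open and its fibres are reduced. Multiplication by $M$ generating sections of $\mathcal L'$ embeds the pull-back of $\Ecal^*$ generically in $\mathcal P^{\oplus M}$. After blowing up $X'$, the image extends to a subbundle, which we call $\Vcal^*$.

Then $|\cdot|_g$ is uniformly equivalent to a smooth metric on $\Vcal^*$ over a dense open set. After renaming $\epsilon$, this gives \eqref{approx} on that set. In particular, the rational isomorphism between $\Vcal$ and $\varpi^*\Ecal$ and its inverse are locally bounded over $\varpi^{-1}(U)$. Both therefore extend holomorphically, and \eqref{approx} holds on $\varpi^{-1}(U)$ by continuity. This proves Theorem \ref{main}. \qed

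\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{exponents}]
After a ramified base change, $\gamma$ lifts to $X'$. The growth exponent of $s$ for $K_\Vcal$ along the lift is a rational number. By \eqref{approx}, it differs by $O(\epsilon)$ from both the upper and the lower limit for $H$. So the limit exists.

Let $c'>c$ be rational and let $\epsilon<c'-c$. The germs of $\Ecal$ with $|s|_{K_\Vcal}=O(d^{c'})$ form a coherent subsheaf, by the direct image theorem applied on a log resolution of $X'$. By \eqref{approx}, the sheaf in the statement is the sum of countably many such subsheaves. It is therefore coherent, by the Noetherian property. Independence of $\omega$ and $H$ follows from Theorem \ref{main}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{weil}]
Let $B$ be a Weil divisor and let $D_i\subset Y$ be an exceptional prime divisor. Consider the exponent of the canonical rational section $s_B$ of $\Ocal_X(B)$ along arcs transverse to $D_i$. For each $\epsilon$, the exponent for $K_\Vcal$ is the same along suitable lifts of all such arcs through general points of $D_i$. So the exponent for $H$ is the same at all very general points. Take it as the coefficient of $D_i$, and add the strict transform of $B$.

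Tensor products of moderate metrics are moderate, and so are smooth metrics on line bundles. Hence Theorem \ref{main}(2) gives additivity and the statement about $\mathbb Q$-Cartier divisors. If $B$ is effective, then $|s_B|_H$ is bounded, so the coefficients are nonnegative.
\end{proof}

\section{Transcendental growth}

We prove Theorem \ref{trans}. The cubic $X$ is singular along three lines, so it is normal, and $\Ecal$ is reflexive of rank one. By Theorem \ref{main}(2), we may assume that $\omega=dd^c|x|^2$ near the origin of the chart $x_0=1$.

Let $X^\circ$ be the torus on which $x_1x_2x_3x_4\ne0$. Near the origin put
$$\xi_i=\log|x_i|^2<0,\qquad\xi_{\max}=\max_i\xi_i .$$
These satisfy $\xi_1+\xi_2=2\xi_3+\xi_4$.

\subsection{The equation}
Write $|1|_H^2=e^{-u}$ on $X^\circ$. After adding a multiple of $|x|^2$, which does not affect exponents, $u$ is harmonic near the origin. The sections $x_1,x_4$ of $\Ecal$ and the sections $1,x_2/x_4$ of $\Ecal^*$ are bounded. Also
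\begin{equation}\label{maxid}
\max(\xi_1,\xi_4)+\max(\xi_2,\xi_4)-\xi_4=\max(\xi_1,\xi_2,2\xi_3,\xi_4).
\end{equation}
Together these give
\begin{equation}\label{rough}
|u-\max(\xi_1,\xi_4)|\le C|\xi_{\max}| .
\end{equation}

Use $(\xi_1,\xi_3,\xi_4)$ as coordinates, and let $v_{ij}=\nabla\xi_i\times\nabla\xi_j$. This is the direction in which $\xi_i$ and $\xi_j$ are constant. The derivatives of the other two $\xi$'s along $v_{ij}$ are nonzero integers.

The Hessian of the K\"ahler potential $\sum e^{\xi_i}$ has cofactor matrix $\sum_{i<j}e^{\xi_i+\xi_j}v_{ij}\otimes v_{ij}$. So, on functions of $\xi$, the Laplacian is a positive multiple of
$$\mathcal D=\sum_{i<j}w_{ij}\,\partial_{v_{ij}}^2,\qquad w_{ij}=e^{\xi_i+\xi_j-\Psi},\qquad\Psi=\log\sum_{i<j}e^{\xi_i+\xi_j}.$$

Suppose that $\xi_i\ge\xi_j\ge\xi_k$ are the three largest of the four numbers. Then $w_{ij}\ge\frac16$ is the largest weight, and $w_{ik}$ is the second largest. The function $\Psi$ is convex. Its second derivative along $v_{ij}$ is the variance of the slopes of the six exponents for the weights $w$, so it is at least $w_{ij}w_{ik}$. Hence
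\begin{equation}\label{barrier}
\mathcal D\Psi\ge w_{ik}/36 .
\end{equation}

\subsection{The tropical solution}
On the region $\xi_1\ge\xi_2$ define
$$u_0=\begin{cases}
\ \xi_1/3&\text{(I) }\ \xi_1\ge\max(\xi_3,\xi_4),\\[2pt]
\ \xi_4/2-\frac16\,\xi_4\,e^{2-2\xi_1/\xi_4}&\text{(II) }\ \xi_3\le\xi_1\le\xi_4,\\[2pt]
\ \xi_4/2+\frac16(\xi_1-\xi_2)\,e^{2-2\xi_3/\xi_4}&\text{(III) }\ \xi_1\le\xi_3\le\xi_4,\\[2pt]
\ \xi_4/2+\frac16(\xi_1-\xi_2)(2\xi_4/\xi_3-1)&\text{(IV) }\ \xi_1\le\xi_4\le\xi_3,\\[2pt]
\ (\xi_1^2-\xi_1\xi_3+\xi_3^2)/(3\xi_3)&\text{(V) }\ \max(\xi_4,2\xi_3)\le\xi_1\le\xi_3,\\[2pt]
\ \xi_1-\xi_3&\text{(VI) }\ \xi_1\le2\xi_3 .
\end{cases}$$
Extend $u_0$ by requiring $u_0-\xi_4/2$ to be odd under the exchange of $\xi_1$ and $\xi_2$.

\begin{lem}\label{trop}
The function $u_0$ is locally $C^{1,1}$. It is affine along $v_{ij}$ wherever $\xi_i$ and $\xi_j$ are the two largest of the four numbers. Moreover
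$$|\nabla^2u_0|\le C/|\xi_{\max}|,\qquad|u_0-\max(\xi_1,\xi_4)|\le C|\xi_{\max}| .$$
\end{lem}

\begin{proof}
Note that $\xi_1-\xi_2=2\xi_1-2\xi_3-\xi_4$. The formulas agree on common walls, so it suffices to compare one transverse derivative on each wall. On the walls I/II, II/III, I/V, IV/V and V/VI, both sides give the following values of $\partial u_0/\partial\xi_1$, respectively:
$$\tfrac13,\qquad\tfrac13e^{2-2\xi_3/\xi_4},\qquad\tfrac13,\qquad\tfrac13(2\xi_4/\xi_3-1),\qquad1 .$$
On the wall III/IV, the functions $e^{2-2y}$ and $2/y-1$ of $y=\xi_3/\xi_4$ agree to first order at $y=1$. Only III, IV and VI have a wall in $\{\xi_1=\xi_2\}$. In these regions the formula for $u_0-\xi_4/2$ is already odd in $\xi_1-\xi_2$. Thus $u_0$ is $C^1$ and piecewise smooth.

If $\xi_1\ge\xi_2$, then $\xi_2\le\xi_3+\xi_4/2<\xi_3$. So the two largest numbers are among $\xi_1,\xi_3,\xi_4$. Each formula is affine in the smallest of these three, as required.

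The two bounds follow from the formulas, which are homogeneous of degree one. In III we have $|\xi_1-\xi_2|\le|\xi_4|$. In II and III the exponential absorbs all powers of its exponent. In IV and V all the variables that occur are comparable to $\xi_3$. For $\xi_1\le\xi_2$, use the symmetry and \eqref{maxid}.
\end{proof}

\subsection{The maximum principle}
By Lemma \ref{trop}, the term of $\mathcal Du_0$ with the largest weight vanishes. So $|\mathcal Du_0|\le Cw_{ik}/|\xi_{\max}|$ almost everywhere. Given $\epsilon>0$, it follows from \eqref{barrier} that the two functions $\pm(u-u_0)+\epsilon\Psi$ are subharmonic on $X^\circ\cap\{|x|<\rho\}$, for some $\rho=\rho(\epsilon)>0$.

By \eqref{rough} and Lemma \ref{trop}, $|u-u_0|\le C\log(1/|x|)$. The function $|x|^{-2}$ is superharmonic on any three-dimensional complex submanifold of $\CBbb^4$. So, for $\kappa>0$,
$$\pm(u-u_0)+\epsilon\Psi-\kappa|x|^{-2}+\kappa\log|x_1x_2x_3x_4|^2$$
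is subharmonic, and it tends to $-\infty$ at $X\setminus X^\circ$. On $\{|x|=\rho\}$ it is bounded above independently of $\kappa$. Apply the maximum principle and let $\kappa\to0$. This gives
$$|u-u_0|\le\epsilon|\Psi|+C_\epsilon .$$

Along the arc $\gamma$ we have $\xi_1=\xi_3=q\log|t|^2$ and $\xi_4=p\log|t|^2$, and $\Psi=O(\log|t|)$. The arc lies in region II. Since $\epsilon$ is arbitrary,
$$\ord_\gamma(x_4)=\lim_{t\to0}\frac{\xi_4-u}{\log|t|^2}=\frac p2+\frac p6\,e^{2-2q/p}.$$
For $q>p$ this is transcendental, because $e$ is. If one pair $(X',\Vcal)$ satisfied \eqref{approx} for all $\epsilon$, every exponent would be rational. This proves Theorem \ref{trans}. \qed

\end{document}
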